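\documentclass[12pt]{article}
\usepackage{amsfonts,amssymb,amsmath,latexsym}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newenvironment{proof}
{\par\addvspace{0.3cm}\noindent{\rm Proof. }}
{\nopagebreak\mbox{}\hfill $\Box$\par\addvspace{0.25cm}}

\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\D}{{\mathbb D}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\trace}{\mathrm{trace\,}}
\newcommand{\Lip}{\mathrm{Lip}}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\iv}{^{-1}}
\newcommand{\iy}{\infty}
\newcommand{\dbar}{\bar\partial}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

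\begin{document}

\title{A second moment criterion for Gaussian fluctuations in planar determinantal ensembles}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the determinantal Coulomb gas of $n$ points in the plane. The reference measure may depend on $n$, and is arbitrary apart from being confined to a disk. We prove that the smooth linear statistics obey a central limit theorem if and only if their variances converge to the Dirichlet energy of the harmonic extension from some compact connected set. Thus the Gaussian free field is the only possible Gaussian limit, and its variance alone forces it to appear. The proof rests on an operator model that yields a Szeg\H{o}-Widom formula for every limit law, Gaussian or not.
\end{abstract}

\section{Introduction}
\label{s1}

For each $n$ let $\m_n$ be a finite positive measure on $\C$, and draw $n$ points from the law
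\be\label{density}
\frac{1}{Z_n}\prod_{j<k}|z_j-z_k|^2\prod_{k=1}^n d\m_n(z_k).
\ee
This is the Coulomb gas at inverse temperature two. It is determinantal with kernel $K_n(z,w)=\sum_{j<n}p_j(z)\overline{p_j(w)}$, where $p_j=p_{j,n}$ are the orthonormal polynomials of $\m_n$ with positive leading coefficients. We are interested in the linear statistics
$$
X_{f,n}=\sum_{k=1}^n f(z_k),\qquad Y_{f,n}=X_{f,n}-\E X_{f,n},
$$
for \emph{test functions} $f\in C_c^\iy(\C)$.

Our only assumption is that the $\m_n$ have infinite support and live in one fixed disk. Finitely supported measures are included by adding a negligible multiple of area measure. So are ensembles that leave a fixed disk with exponentially small probability, since conditioning on the disk preserves the form (\ref{density}).

Let $S\subset\C$ be a continuum, that is, a nonempty compact connected set. Write $f^S$ for the bounded continuous function which equals $f$ on $S$ and is harmonic elsewhere, and put
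\be\label{energy}
\cE_S(f)=\frac1{4\pi}\int_\C|\nabla f^S|^2\,dA=-\frac1{4\pi}\int_\C f^S\Delta f\,dA
\ee
for real $f$. Here $dA$ is area measure, and the second equality is the Dirichlet principle. If $S$ is a point, we set $\cE_S=0$. Up to a constant factor, the Gaussian field with variance $\cE_S$ is the Laplacian of a Gaussian free field which has been made harmonic off $S$. The following examples show the range of known behavior.

\vspace{.3cm}
\noindent
{\it Points on a curve.} For arc length on the unit circle $\T$, the strong Szeg\H{o} theorem is a central limit theorem (CLT) for $Y_{f,n}$ with variance $\cE_\T(f)$. The analogous result holds on an interval \cite{Jo98,BD17} and on sufficiently smooth Jordan curves and arcs \cite{Jo22,CJV,JW}, for large classes of weights.

\vspace{.3cm}
\noindent
{\it Random normal matrices.} If $d\m_n=e^{-nU}dA$, the points fill a compact set $S$, the droplet. A CLT with variance $\cE_S(f)$ is proved in \cite{RV} for the Ginibre ensemble. It is proved in \cite{AHM15} for real-analytic potentials with a connected droplet, a smooth boundary and no outposts. See also \cite{LS,BBNY}.

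\vspace{.3cm}
\noindent
{\it Several components.} If the droplet is disconnected, the number of points in a component has fluctuations of order one, and the limit laws contain a discrete Gaussian \cite{Pa,ACC,AC}.

\vspace{.3cm}
\noindent
{\it Truncated Bergman process.} For area measure on the unit disk $\D$, most points approach the connected set $\T$. The CLT fails all the same, because a nontrivial point process survives inside the disk.

\vspace{.3cm}

Ehrhardt and Rider \cite{ER} set out to find criteria on the reference measure that decide whether a CLT holds. For radial measures and functions of $\arg z$, they expressed the order-one limit laws by operator determinants, and they singled out as the basic open problem the question of when such a law is Gaussian. The CLTs listed above give sufficient conditions, each for a particular class of measures. We know of no earlier necessary and sufficient condition for (\ref{density}). Our main result provides one for smooth statistics, with no symmetry or regularity of the measures.

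\begin{theorem}\label{thm1}
The following are equivalent.
\begin{enumerate}
\item[(a)] For every real test function $f$, the variable $Y_{f,n}$ converges in law to a Gaussian, possibly of variance zero.
\item[(b)] There is a continuum $S$ such that $\Var\, X_{f,n}\to\cE_S(f)$ for every real test function $f$.
\end{enumerate}
Every continuum occurs in (b) for some sequence $\m_n$.
\end{theorem}

The implication (a)$\Rightarrow$(b) says that no choice of walls, lattices or rapidly oscillating weights can produce a new Gaussian field, such as a massive one or one with variance $c\,\cE_S$, $c\neq 0,1$. In all the CLTs above the variance depends on the weight only through a set, and \cite{JW} asks for an explanation of this fact. At inverse temperature two it is a consequence of Gaussianity itself. The implication (b)$\Rightarrow$(a) reduces the proof of a CLT to the asymptotics of $|K_n(z,w)|^2$. The set $S$ may have positive area, infinitely many holes, slits, and a boundary which is not locally connected. Unless it is a point, it is determined by $\cE_S$.

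The proof also identifies the orthogonal polynomials.

\begin{theorem}\label{thm2}
Assume that the conditions of Theorem \ref{thm1} hold and that $S$ is not a point. Let $\psi(t)=\sum_{m\le1}\psi_mt^m$, $\psi_1>0$, map $\{|t|>1\}$ conformally onto the unbounded component of $\C\setminus S$, and put $\psi_m=0$ for $m>1$. Then
$$
\int z\,p_{n+k}\,\overline{p_{n+j}}\,d\m_n\to\psi_{j-k},\qquad j,k\in\Z,
$$
and $|p_n|^2d\m_n$ converges weakly to the equilibrium measure of $S$.
\end{theorem}

On the real line this is a converse to the CLT of Breuer and Duits \cite{BD17}. In the plane these asymptotics do not imply a CLT, as the truncated Bergman process shows.

Behind both theorems is a description of all limit laws.

\begin{theorem}\label{thm3}
Every sequence $\m_n$ has a subsequence with the following property. There are a bounded Borel set $E\subset\C$, a bounded normal operator $N$ and an orthogonal projection $P$, with $[N,P]$ Hilbert-Schmidt and $(I-P)NP$ of rank at most one, such that for all real test functions $f$
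\be\label{SW}
\E\, e^{Y_{f,n}}\to\exp\Big(\frac1{8\pi}\int_E|\nabla f|^2\,dA\Big)\,\det\Big(T(e^f)e^{-T(f)}\Big).
\ee
Here $T(f)$ is the compression of $f(N)$ to the range of $P$. Moreover, the measures $|z-w|^2|K_n(z,w)|^2\,d\m_n(z)\,d\m_n(w)$ converge weakly, and the restriction of their limit to the diagonal is $\pi\iv 1_E\,dA$.
\end{theorem}

The value $1/\pi$ is the one prescribed for a conductor by the Stillinger-Lovett sum rule. So at almost every point the gas either satisfies that rule exactly or has no local fluctuations at all.

Some ingredients come from earlier work. Determinants like the one in (\ref{SW}) appear in \cite{ER}. They also appear in \cite{BD17,DK}, where they are built from right limits of banded recurrence matrices. In the plane a right limit sees only the outer boundary, and we take the limit of the whole Hilbert space instead. The dichotomy in Theorem \ref{thm3} is deduced from the integrality theorem of Carey and Pincus \cite{CP}. The idea of reading off Berezin measures from a CLT by inserting a point charge is from \cite{AHM11}. Lemma \ref{l5.3} is modeled on the way in which Szeg\H{o}'s theorem leads to analytic disks in the theory of Dirichlet algebras \cite{We,SW}.

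Section \ref{s2} constructs the limit operators, and Section \ref{s3} proves Theorem \ref{thm3}. Section \ref{s4} computes the response of an arbitrary ensemble to a unit charge. In Section \ref{s5} this yields (a)$\Rightarrow$(b) and Theorem \ref{thm2}. The converse occupies Sections \ref{s6} and \ref{s7}, with a geometric lemma deferred to the appendix.

Two settings fall outside our framework. One is that of ensembles spread over the whole sphere. The other is that of non-smooth test functions. In particular, we do not treat the conjecture of \cite{ER} in its original form, which concerns angular statistics alone.

\section{Limit operators and Hilbert-Schmidt estimates}
\label{s2}

After a dilation all measures live on $\overline\D$. Test functions are complex-valued unless stated otherwise. Only their values near $\overline\D$ matter, so polynomials in $z,\bar z$ are allowed. We identify functions with multiplication operators, take inner products to be linear in the first slot, and drop the index $n$ from $X_{f,n}$ and $Y_{f,n}$.

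For $k\in\Z$, let $P_{n,k}$ be the projection of $H_n=L^2(\m_n)$ onto the polynomials of degree less than $n+k$. Let $\E_{n,k}$ be the expectation for $n+k$ points with reference measure $\m_n$. We omit the index $k=0$ and write $Q_n=I-P_n$. The standard determinantal formulas read $\E_n e^{X_f}=\det(P_ne^fP_n)$ and
\begin{align*}
\E_n[Y_fY_g]&=\trace(P_ngQ_nfP_n)\\
&=\frac12\iint (f(z)-f(w))(g(z)-g(w))|K_n(z,w)|^2\,d\m_n(z)\,d\m_n(w).
\end{align*}
The operator $Q_nzP_n$ has rank one and norm $\alpha_n=\ip{zp_{n-1}}{p_n}\le1$. Taking $g=\bar f$ and comparing with the case $f=z$ gives the familiar bound
\be\label{lip}
\|Q_nfP_n\|_2\le\alpha_n\,\Lip(f)
\ee
for the Hilbert-Schmidt norm.

To \emph{tilt} by a real test function $g$ is to replace $\m_n$ by $e^g\m_n$. Up to a unitary map, this keeps $H_n$ and multiplies the range of each $P_{n,k}$ by $e^{g/2}$. Tilted objects carry a superscript $g$. For real $f$,
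\be\label{taylor}
\log\E_ne^{Y_f}=\int_0^1(1-s)\,\Var^{sf}X_f\,ds\le\tfrac12\Lip(f)^2 .
\ee
Hence the moments and exponential moments of $Y_f$ are bounded, uniformly over all reference measures on $\overline\D$ and all numbers of points. We use this without comment when passing to limits.

Fix a free ultrafilter on the positive integers. From now on, limits in $n$ are taken along it. Let $H$ be the Hilbert space of bounded sequences $u_n\in H_n$, with inner product $\lim\ip{u_n}{v_n}$, modulo null sequences. A bounded sequence of operators $A_n$ induces an operator $A$ on $H$ with $\|A\|=\lim\|A_n\|$. In this way $z$ induces a normal operator $N$, and a continuous function $f$ induces $f(N)$, which we still denote by $f$. Let $W_k$ be the range of the projection induced by $P_{n,k}$, and let $e_k=(p_{n+k})$. Then
$$
W_{k+1}=W_k\oplus\C e_k,\qquad NW_k\subset W_{k+1}.
$$
We write $W=W_0$, $P$ for the projection onto $W$, and $Q=I-P$. By (\ref{lip}), every commutator $[f,P]$ with a test function is Hilbert-Schmidt. For invertible $G$, the projection onto $GW$ is
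\be\label{proj}
GP\,(PG^*GP)\iv PG^*,
\ee
the inverse being taken on $W$. In particular $P^g-P$ is compact.

The \emph{active part} of $H$ is the smallest subspace which reduces $N$ and $P$ and contains the ranges of $[N,P]$ and $[N^*,P]$. It is separable. Its orthogonal complement, the \emph{inert part}, is the largest common reducing subspace on which $N$ and $P$ commute. Every eigenvector of $N$ that lies in $W$ is inert.

Some variance is lost in passing to $H$, and we need to keep track of it. Apply the same limit construction to the Hilbert spaces $\cC_2(H_n)$ of Hilbert-Schmidt operators. In the resulting space, the sequences of rank one operators span a copy of $\cC_2(H)$, and the orthogonal projection onto this copy sends $(A_n)$ to the induced operator $A$. The orthogonal complement therefore consists of the sequences with $\lim\|A_n\|=0$, which we call \emph{diffuse}. Bounded sequences of operators act from the left and the right, and they preserve both summands. A sequence that induces a compact operator annihilates all diffuse elements, because it can be approximated in norm by sequences of bounded rank.

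\begin{lemma}\label{l2.1}
Let $\xi$ be the diffuse part of $(Q_n\bar zP_n)$, and define a finite positive measure $\rho$ by $\int f\,d\rho=\ip{f\xi}{\xi}$. Then $f\xi=\xi f$ for continuous $f$, and
\be\label{cov}
C(f,g):=\lim\E_n[Y_fY_g]=\trace(PgQfP)+\int\dbar f\,\partial g\,d\rho
\ee
for all test functions. The measure $\rho$ is unchanged by tilting.
\end{lemma}

\begin{proof}
Let $d(f)$ be the diffuse part of $(Q_nfP_n)$. We have
$$
Q_nfgP_n=Q_nfQ_n\cdot Q_ngP_n+Q_nfP_n\cdot P_ngP_n,
$$
and $[f,P]$, $[g,P]$ are compact. So $d(fg)=f\,d(g)+d(f)\,g$. Also $d(z)=0$, since $Q_nzP_n$ has rank one. Computing $d(z\bar z)$ in both orders gives $z\xi=\xi z$. Left and right multiplication by $z$ are commuting normal operators. Their difference is thus normal, and $\bar z\xi=\xi\bar z$ as well. It follows that $\xi$ commutes with continuous functions and that $d(f)=(\dbar f)\xi$ for polynomials in $z,\bar z$. By (\ref{lip}) the last identity extends to test functions. Now (\ref{cov}) is the inner product of $(Q_nfP_n)$ and $(Q_n\bar gP_n)$, computed in the two summands.

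With $G=e^{g/2}$ one has $Q_n^g\bar zP_n^g=Q_n^gG\,(Q_n\bar zP_n)\,G\iv P_n^g$. As $P^g-P$ is compact, $\xi^g=QG\xi G\iv P=\xi$.
\end{proof}

\section{Determinant asymptotics}
\label{s3}

We first determine $\rho$. An operator is subnormal if it is the restriction of a bounded normal operator to an invariant subspace. We use the following result. \emph{If $L$ is subnormal and $[L^*,L]$ is trace class, then there is a compactly supported integrable function $\nu$ with values in $\{0,1,2,\dots\}$ such that}
\be\label{CP}
\trace[L^{*j}L^k,L]=\frac1\pi\int\dbar(\bar z^jz^k)\,\nu\,dA,\qquad j,k\ge0.
\ee
Up to the sign convention, $\nu$ is the principal function of $L$. See \cite{MP} for the trace formula and \cite{CP} for the integrality.

\begin{proposition}\label{p3.1}
There is a Borel set $E\subset\overline\D$ with $d\rho=\pi\iv1_E\,dA$.
\end{proposition}

\begin{proof}
Since $C(f,z)=C(z,f)$, formula (\ref{cov}) gives
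\be\label{HH}
\trace[T(f),T(z)]=-\int\dbar f\,d\rho .
\ee
The space $W$ need not be invariant, but for $u\in W$ we have $Nu=Tu+\ell(u)e_0$, where $T=T(z)$ and $\ell(u)=\ip{Nu}{e_0}$. We repair this defect by attaching a large circle.

Let $t$ be the coordinate on $\T$, let $H^2\subset L^2(\T)$ be the Hardy space, and consider $\tilde N=N\oplus rt$ on $H\oplus L^2(\T)$ for large $r$. Put $\epsilon_j=r^{j+1/2}t^j$. Define an operator $\Gamma$, equal to zero on the orthogonal complement of $W\oplus H^2$, by
$$
\Gamma u=\sum_{j\ge0}\ell(T^ju)\,\epsilon_{-j-1}\quad(u\in W),\qquad \Gamma\epsilon_j=N^je_0\quad(j\ge0).
$$
Its trace norm is $O(r^{-1/2})$, so $I+\Gamma$ is invertible. Directly from the definitions,
$$
\tilde N(I+\Gamma)u=(I+\Gamma)(Tu+\ell(u)\epsilon_0),\qquad \tilde N(I+\Gamma)\epsilon_j=(I+\Gamma)\epsilon_{j+1}.
$$
Thus $(I+\Gamma)(W\oplus H^2)$ is invariant. Let $L$ be the restriction of $\tilde N$ to it.

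By (\ref{proj}), the projection onto this space differs from the projection onto $W\oplus H^2$ by a trace class operator. Such a change keeps commutators of compressions in the trace class and does not alter their traces. The summand $H^2$ contributes $\pi\iv\int_{|z|<r}\dbar f\,dA$ to the trace in (\ref{HH}). Comparison with (\ref{CP}) gives $\pi\,d\rho=(1_{\{|z|<r\}}-\nu)\,dA$. Since $\rho\ge0$ and $\nu$ takes nonnegative integer values, this density takes only the values $0$ and $1$.
\end{proof}

We can now prove Theorem \ref{thm3}. By (\ref{lip}), (\ref{taylor}) and separability, there is a subsequence along which the Laplace transforms and the measures in the theorem converge. Choose an ultrafilter containing it. Third moments are uniformly bounded, so the integrand in (\ref{taylor}) is equicontinuous in $s$. Hence, for real $f$,
\be\label{laplace}
\lim\log\E_ne^{Y_f}=\frac1{8\pi}\int_E|\nabla f|^2dA+\int_0^1(1-s)\,\|Q^{sf}fP^{sf}\|_2^2\,ds .
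\ee
Put $T_s=T(e^{sf})$. The operator $T_s\iv T_s'-T(f)=T_s\iv Pe^{sf}QfP$ is a smooth trace class function of $s$ which vanishes at $s=0$. Therefore $T_se^{-sT(f)}$ is the identity plus a trace class operator, and the logarithmic derivative of its determinant is $\trace(T_s\iv T_s'-T(f))$. The next derivative is
$$
\trace T_s\iv(T_s''-T_s'T_s\iv T_s')=\|Q^{sf}fP^{sf}\|_2^2,
$$
by (\ref{proj}). This proves (\ref{SW}).

The limit of $|z-w|^2|K_n|^2d\m_n\,d\m_n$ is the joint spectral measure of left and right multiplication by $z$ at the vector $([z,P_n])$. The diffuse part of this vector is $-\xi^*$, which contributes $\rho$ on the diagonal. The other part, $[N,P]$, gives no mass to the diagonal. Indeed, a Hilbert-Schmidt operator commuting with $N$ is a limit of finite rank operators $F$ commuting with $N$ and $N^*$, and for these $\trace(F^*[N,P])=0$. Theorem \ref{thm3} is proved.

\section{On the insertion of a charge}
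\label{s4}

For $a\in\C$ and $\delta>0$ put $w_{a,\delta}(z)=|z-a|^2+\delta$, and define
$$
B_{a,\delta}(f)=\lim\Big(\E_{n,1}X_f-\E_n^{\log w_{a,\delta}}X_f\Big).
$$
This compares $n+1$ free points with $n$ points and a smeared unit charge at $a$. Let $\cK_a$ be the orthogonal complement in $W_1$ of $(N-a)W$ and $W\cap\ker(N-a)$. By the spectral measure of a vector $k$ we mean the measure $f\mapsto\ip{fk}{k}$.

\begin{proposition}\label{p4.1}
Each $B_{a,\delta}$ is a probability measure, and $\dim\cK_a\le1$. As $\delta\to0$, $B_{a,\delta}$ converges weakly to a measure $B_a$. If $\cK_a=\{0\}$, then $B_a$ is the point mass at $a$. Otherwise it is the spectral measure of a unit vector in $\cK_a$.
\end{proposition}

\begin{proof}
Let $A_n$ be multiplication by $z-a$, as a map from the range of $P_n$ to that of $P_{n,1}$. On the latter space put
$$
F_n=\delta(A_nA_n^*+\delta)\iv,\qquad D_n=F_n-\delta(A_n^*A_n+\delta)\iv P_n .
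$$
This is the usual resolvent regularization of the index, and $\trace D_n=1$. The tilted mean of $X_f$ equals
$$
\trace\big[(A_n^*A_n+\delta)\iv(A_n^*P_{n,1}fA_n+\delta P_nfP_n)\big]=\trace(fP_{n,1})-\trace(fD_n),
$$
so $B_{a,\delta}(f)=\lim\trace(fD_n)$. With $Z_n=Q_n(\bar z-\bar a)P_{n,1}$ we have
\be\label{AZ}
P_{n,1}|z-a|^2P_{n,1}=A_nA_n^*+Z_n^*Z_n .
\ee
The inverse of a positive matrix dominates the inverse of any of its compressions. Hence, with $w=w_{a,\delta}$,
$$
(A_nA_n^*+\delta)\iv\ge(P_{n,1}wP_{n,1})\iv\ge(P_nwP_n)\iv P_n=(A_n^*A_n+\delta)\iv P_n .
$$
Thus $D_n\ge0$, and $B_{a,\delta}$ is a probability measure.

Let $A,F,D,Z$ be the induced operators. As $\delta\to0$, $F$ converges strongly to the projection onto $\ker A^*$, and $\delta(A^*A+\delta)\iv$ converges strongly to the projection onto $\ker A=W\cap\ker(N-a)$. By normality of $N$ we have $\ker A^*=\ker A\oplus\cK_a$.

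If $k\in\cK_a$ is a unit vector, it follows that $\ip{Dk}{k}\to1$. Since $D_n\ge0$ has trace one, this cannot happen for two orthogonal vectors. For the same reason,
$$
|B_{a,\delta}(f)-\ip{fk}{k}|\le2\|f\|_\iy\,(1-\ip{Dk}{k})^{1/2}\to0 .
$$

Now suppose that $\cK_a=\{0\}$. The matrices $A_nA_n^*$ and $A_n^*A_n$ have the same nonzero eigenvalues, so (\ref{AZ}) gives $\trace(|z-a|^2D_n)=\trace(Z_nF_nZ_n^*)$. The diffuse part of $(Z_n)$ is $\xi$, and $F-(\delta/w)P$ is compact. Consequently
$$
B_{a,\delta}(|z-a|^2)=\trace(ZFZ^*)+\int\frac{\delta}{|z-a|^2+\delta}\,d\rho .
$$
The first term tends to zero, because $Z$ is Hilbert-Schmidt and vanishes on $\ker A^*=\ker A$. The second tends to zero by Proposition \ref{p3.1}.
\end{proof}

\section{Limit theorems: necessity}
\label{s5}

Assume (a) of Theorem \ref{thm1}, and let $\alpha=\lim\alpha_n$, so that $\alpha^2=C(z,\bar z)$. If $\alpha=0$, then (\ref{lip}) shows that (b) holds with $S$ a point. So let $\alpha>0$. We will show that the measures $B_a$ are the harmonic measures of a continuum.

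\begin{lemma}\label{l5.1}
For every $k\in\Z$, the limiting covariance of the ensemble of $n+k$ points is $C$, and $\ip{Ne_{k-1}}{e_k}=\alpha$. All $e_k$ have the same spectral measure $\omega$. Moreover
\be\label{response}
B_{a,\delta}(f)=\omega(f)-C(f,\log w_{a,\delta}),
\ee
and the measures $B_a$ are unchanged by tilting.
\end{lemma}

\begin{proof}
For real $g$ put $\Lambda_k(g)=\lim\log\E_{n,k}\exp(X_g-\E_nX_g)$ and $\beta_k=\Lambda_{k+1}-\Lambda_k$. Let $h_j$ be the squared norm of the $j$-th monic orthogonal polynomial. Then
$$
\beta_k(g)=\lim\log(h^g_{n+k}/h_{n+k}),\qquad \ip{zp_{j-1}}{p_j}^2=h_j/h_{j-1},
$$
and the extremal property of $h_j$ gives $|\beta_k(g)|\le\|g\|_\iy$.

Call $k$ good if $\Lambda_k(g)-\frac12C(g,g)$ is linear in $g$. By assumption $0$ is good. If $k$ is good, then tilting by $g$ shifts the limiting mean of $X_f$ by $C(f,g)$ and leaves the limiting covariance equal to $C$. In particular $\lim h^g_{n+k}/h^g_{n+k-1}=C(z,\bar z)=\alpha^2>0$ for every $g$. Hence $\beta_k=\beta_{k-1}$, that is,
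$$
\Lambda_{k+1}+\Lambda_{k-1}=2\Lambda_k .
$$
The functions $s\mapsto\exp\Lambda_{k\pm1}(sg)$ are thus the Laplace transforms of two probability measures whose convolution is Gaussian. By Cram\'er's decomposition theorem, both measures are Gaussian. So $\beta_k(sg)$ is a polynomial in $s$ which is $O(|s|)$. It must be linear, and its slope is the difference of the means, $\ip{ge_k}{e_k}$. Therefore $k\pm1$ are good.

By induction every $k$ is good, and $\beta_k(g)=\ip{ge_k}{e_k}$ does not depend on $k$. Finally, the formula for the shift of the mean gives
$$
B^g_{a,\delta}(f)=\omega(f)+C(f,g)-C(f,g+\log w_{a,\delta}),
$$
which is the right side of (\ref{response}) for every $g$.
\end{proof}

Let $M$ be the closed span of the $e_k$, identified with $L^2(\T)$ by $e_k=t^k$, and let $V=\bigcap_kW_k$. Then $V$ and $V\oplus M$ are invariant under $N$. Also $W_k=V\oplus M_k$, where $M_k$ is spanned by the $t^j$ with $j<k$.

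\begin{lemma}\label{l5.2}
The space $M$ reduces $N$, which acts on it as multiplication by a bounded function $\psi(t)=\alpha t+\sum_{m\ge0}c_mt^{-m}$. This function maps $\{|t|>1\}\cup\{\iy\}$ conformally onto a domain $\Omega_\iy$. For finite $a\in\Omega_\iy$, $B_a$ is the harmonic measure of $\Omega_\iy$ at $a$, and $\cK_a\subset M$. For $a\notin\Omega_\iy$ we have $\cK_a\subset V$.
\end{lemma}

\begin{proof}
Let $J=(J_{jk})$ be the matrix of the compression of $N$ to $M$. The compression of $N^m$ is then $J^m$. We know that $J_{k+1,k}=\alpha$, that $J_{jk}=0$ for $j>k+1$, and that $J_{kk}=\omega(z)$. Suppose that $m\ge1$ and that $J_{j,j+i}$ is independent of $j$ for all $i<m$. Expanding the matrix products,
$$
(J^{m+1})_{kk}=\alpha^m\sum_{j=k-m}^{k}J_{j,j+m}+\mathrm{const},\qquad
\alpha(J^m)_{k-1,k}=\alpha^m\sum_{j=k-m}^{k-1}J_{j,j+m}+\mathrm{const},
$$
with constants independent of $k$. The left sides are $\omega(z^{m+1})$ and, by (\ref{cov}) for $n+k$ points, $C(z,z^m)$. Subtracting, we see that $J_{k,k+m}$ is independent of $k$. So $J$ is multiplication by a bounded function $\psi$ of the stated form.

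The component of $Ne_k$ in $V$ has squared norm $\omega(|z|^2)-\|\psi\|^2_{L^2}$, which does not depend on $k$. The sum of these numbers over $k\ge0$ is at most $\|PNQ\|_2^2$, so they vanish. Thus $M$ is invariant. The restriction of $N$ to $M$ is normal, so $M$ is reducing.

Regard $M_1$ as the Hardy space of the exterior disk. The part of $\cK_a$ in $M$ is the orthogonal complement of $t\iv(\psi-a)M_1$ in $M_1$. It contains the Szeg\H{o} kernel at every $\zeta$ with $|\zeta|>1$ and $\psi(\zeta)=a$. Since $\dim\cK_a\le1$, the map $\psi$ is injective and this kernel spans $\cK_a$. After normalization, its spectral measure is the image under $\psi$ of the Poisson measure at $\zeta$, which is harmonic measure.

If $a\notin\Omega_\iy$, then $1/(\psi-a)$ is univalent, and so belongs to $H^p$ for $p<1/2$ \cite[Thm.~3.16]{Du}. Hence $t\iv(\psi-a)$ is outer, and $\cK_a$ has no part in $M$.
\end{proof}

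The next lemma finds the holes of the continuum.

\begin{lemma}\label{l5.3}
Let $\cA$ be the set of $a\notin\Omega_\iy$ with $\cK_a\ne\{0\}$. Then $\cA$ is the union of a countable set and a family of disjoint bounded simply connected domains. If $a$ lies in such a domain $\Omega$, then $B_a$ is the harmonic measure of $\Omega$ at $a$.
\end{lemma}

\begin{proof}
The inert part of $V$ reduces $N$ and contributes nothing to $\cK_a$, before or after tilting, so we discard it. Then $V$ is separable and contains no eigenvectors of $N$. With $L=N|_V$, the set $\cA$ consists of those $a\in\C$ for which $\ker(L-a)^*\neq\{0\}$, and this kernel is $\cK_a$. Choose a unit vector $k_a$ in it. Write $u(a)=\ip{u}{k_a}$ for $u\in V$, so that $(Lu)(a)=a\,u(a)$.

For a smooth weight $w>0$, let $T_V(w)$ be its compression to $V$. The reproducing kernel of $V$ for the norm $\ip{wu}{u}^{1/2}$ is
$$
K_w(a,b)=\ip{T_V(w)\iv k_b}{k_a}.
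$$
Write $K=K_1$, and let $\hat K_w(a,b)=K_w(a,b)/\sqrt{K_w(a,a)K_w(b,b)}$.

\emph{Step 1: Szeg\H{o}'s formula.} The vector $e^{g/2}T_V(e^g)\iv k_a$ lies in $\cK_a^g$. By Proposition \ref{p4.1} and Lemma \ref{l5.1},
$$
\frac{d}{ds}\log K_{e^{sg}}(a,a)=-B_a^{sg}(g)=-B_a(g).
$$
Therefore
\be\label{szego}
\inf\{\ip{wu}{u}:u\in V,\ u(a)=1\}=\exp\int\log w\,dB_a
\ee
for smooth $w>0$. Applying this to $w+\varepsilon$ and letting $\varepsilon$ decrease to zero extends it to smooth $w\ge0$.

\emph{Step 2: principal minors.} Let $F\subset\C\setminus\{a\}$ be finite, $F'=F\cap\cA$, and $q(z)=\prod_{b\in F}(z-b)$. The kernel of $q(L)^*$ is spanned by the $k_b$ with $b\in F'$. So $q(L)V$ is dense in the space of $v\in V$ that vanish on $F'$. Use (\ref{szego}) with $w=e^g|q|^2$, substitute $v=q(L)u$, and divide by (\ref{szego}) for $w=e^g$. This gives
\be\label{minors}
\frac{\det\hat K_{e^g}[F'\cup\{a\}]}{\det\hat K_{e^g}[F']}=\prod_{b\in F}e^{-2G(a,b)},\qquad
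G(a,b):=\int\log\Big|\frac{z-b}{a-b}\Big|\,dB_a(z).
\ee
Here brackets denote principal submatrices. They are nonsingular, since eigenvectors for distinct eigenvalues are independent.

By (\ref{minors}), the principal minors of $\hat K_{e^g}$ do not depend on $g$. Those of orders two and three determine the moduli $|\hat K_{e^g}(a,b)|$ and, up to complex conjugation, the triple products $\hat K_{e^g}(a,b)\hat K_{e^g}(b,c)\hat K_{e^g}(c,a)$. By continuity along $sg$, $0\le s\le1$, the triple products themselves do not depend on $g$.

\emph{Step 3: the Szeg\H{o} kernel.} Fix $o\in\cA$, and let
$$
K^o(a,b)=K(a,b)-K(a,o)K(o,b)
$$
be the reproducing kernel of $\{v\in V:v(o)=0\}$. For finitely many coefficients $c_a$,
$$
\sum_{a,b} c_a\bar c_b\,K_w(a,b)=\sup_{u\ne0}\frac{|\sum_a c_a\,u(a)|^2}{\ip{wu}{u}} .
$$
Take $w=w_{o,\delta}$, let $\delta$ decrease to zero, and substitute $v=(L-o)u$. For $a,b\ne o$ we find that $K_w(a,b)\to K^o(a,b)/\big((a-o)\overline{(b-o)}\big)$. By Step 2, the normalization of $K^o$ has the same moduli and triple products as $K$ on $\cA\setminus\{o\}$.

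In particular, $K(a,b)=0$ implies $K^o(a,b)=0$, and so $K(a,o)K(o,b)=0$. As $o$ is arbitrary, $K(a,b)\ne0$ is an equivalence relation on $\cA$. By separability it has countably many classes. On the class $\Omega$ of $o$, equality of the moduli and triple products means that $K^o(a,b)=\varphi(a)\overline{\varphi(b)}K(a,b)$ for some function $\varphi$ with $|\varphi(a)|^2=1-|K(a,o)|^2<1$. Solving for $K$,
\be\label{szk}
K(a,b)=\frac{K(a,o)\overline{K(b,o)}}{1-\varphi(a)\overline{\varphi(b)}},\qquad a,b\in\Omega .
\ee

\emph{Step 4: uncountable classes are domains.} Let $\Omega$ be uncountable, and let $s_\zeta(t)=(1-\bar\zeta t)\iv$. By (\ref{szk}), the map $k_b\mapsto\overline{K(b,o)}\,s_{\varphi(b)}$ is isometric. So $\varphi$ is injective, and $\varphi(\Omega)$ has an accumulation point in $\D$. The closed span of the $k_b$, $b\in\Omega$, is therefore identified with all of $H^2$.

This span is invariant under $L^*$. The compression $L_0$ of $L$ to it satisfies $(L_0h)(\varphi(b))=b\,h(\varphi(b))$ for $h\in H^2$. By the identity theorem, $L_0$ is multiplication by $\chi=L_01$, and $\chi(\varphi(b))=b$. So $\chi$ is bounded, and $L^*s_\zeta=\overline{\chi(\zeta)}s_\zeta$ for \emph{every} $\zeta\in\D$. Since the eigenspaces are one-dimensional, $\chi$ is injective. No $s_\zeta$ is orthogonal to $s_0=k_o$, so $\Omega=\chi(\D)$ and $\varphi=\chi\iv$.

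Finally, take $a=o$ and $F=\{b\}$ in (\ref{minors}). We get $G(o,b)=-\log|\varphi(b)|$ for $b\in\Omega$, and $G(o,b)=0$ for $b\notin\Omega$. This is the Green function of $\Omega$. Thus $B_o$ has the same logarithmic potential as the harmonic measure at $o$, and the two measures agree.
\end{proof}

Let $S$ be the complement of $\Omega_\iy$ and of the domains in Lemma \ref{l5.3}. It is compact and contains $\partial\Omega_\iy$. It is connected, because all components of its complement in the sphere are simply connected. By Proposition \ref{p4.1} and the last two lemmas, $B_a(f)=f^S(a)$ for all but countably many $a$.

For a real test function $f$, the functions $f_\delta=\frac1{4\pi}\int\Delta f(a)\log w_{a,\delta}\,dA(a)$ are convolutions of $f$ with an approximate identity, and they converge to $f$ in $C^1$. Using (\ref{lip}), (\ref{response}), $\int\Delta f\,dA=0$ and dominated convergence, we obtain
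$$
C(f,f)=\lim_{\delta\to0}C(f,f_\delta)=-\lim_{\delta\to0}\frac1{4\pi}\int\Delta f(a)\,B_{a,\delta}(f)\,dA(a)=\cE_S(f).
$$
Under (a) the variances converge in the ordinary sense, so this proves (b).

The set $S$ is determined by the limiting variance, and hence does not depend on the ultrafilter. Lemma \ref{l5.2} therefore also proves Theorem \ref{thm2}.

\section{Resolvents and harmonic measure}
\label{s6}

We now assume (b) of Theorem \ref{thm1}. If $S$ is a point there is nothing to prove, so we exclude that case. If $f$ vanishes near $S$, then $C(f,\bar f)=0$, and by (\ref{cov}) $f$ commutes with $P$. It follows that $\rho$ is supported on $S$, and that the spectrum of $N$ on the active part lies in $S$.

For $a\notin S$, let $r_a$ be a test function equal to $1/(z-a)$ near $S$. The operator $Qr_aP$ vanishes on $(N-a)W_{-1}$ and on $W\cap\ker(N-a)$. By Proposition \ref{p4.1}, applied to $n-1$ points, it has rank at most one. From here on we discard the inert part and write $R_a=(N-a)\iv$. There are then vectors $k_a\in W$ and $l_a\in W^\perp$ with
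$$
QR_au=\ip{u}{k_a}\,l_a,\qquad u\in W.
$$
By (\ref{cov}), (\ref{energy}) and Green's formula,
\be\label{lk}
\ip{fl_a}{k_a}=C(r_a,f)=-\frac1{4\pi}\int f^S\Delta r_a\,dA=\partial f^S(a).
\ee

Fix a component $\Omega$ of the complement of $S$ in the sphere, and a finite point $o\in\Omega$. Let $\chi:\D\to\Omega$ be conformal with $\chi(0)=o$, and let $\varphi=\chi\iv$. The letters $a,b,c$ denote finite points of $\Omega$, and $\omega_a$ is the harmonic measure at $a$.

The \emph{Hardy model} of $\Omega$ is the space $L^2(\T)$, with $N$ multiplication by the boundary values of $\chi$, and $W=H^2$. In this model, with $\zeta=\varphi(a)$,
\be\label{model}
k_a=\frac1{1-\bar\zeta t},\qquad l_a=\frac{\varphi'(a)}{t-\zeta}.
\ee
Differentiating the Poisson integral shows that $\ip{fl_a}{k_a}=\partial f^S(a)$ in the model as well. Our task is to recover the model from this one identity.

Put $K(a,b)=\ip{k_b}{k_a}$ and $L(a,b)=\ip{l_a}{l_b}$. Their product is $\ip{R_b^*l_a}{k_a}$, which by (\ref{lk}) has the same value as in the model:
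\be\label{KL}
K(a,b)L(a,b)=\frac{\varphi'(a)\overline{\varphi'(b)}}{(1-\varphi(a)\overline{\varphi(b)})^2}.
\ee
In particular $K$ and $L$ never vanish. We may therefore rescale $k_a$ and $l_a$ so that $K(a,o)=1$ for all $a$, as in (\ref{model}). Then $l_a=QR_ak_o$ is holomorphic in $a$, and $k_a=PR_a^*l_o/L(o,a)$ is antiholomorphic. The following identities are of the type known as Fay identities.

\begin{lemma}\label{l6.1}
Let $\gamma(a,c)=\ip{R_ck_o}{k_a}-1/(a-c)$. For distinct $a,b,c$ and $u\in W$,
\begin{align}
\ip{R_cu}{k_a}&=\frac{\ip{u}{k_a}}{a-c}+\gamma(a,c)\ip{u}{k_c},\label{g1}\\
QR_al_c&=\frac{l_c}{c-a}-\gamma(a,c)\,l_a,\label{g2}\\
\ip{R_bl_c}{k_a}&=-\gamma(a,b)\gamma(b,c)-\frac{(a-c)\gamma(a,c)}{(a-b)(b-c)},\label{g3}\\
\gamma(a,b)\gamma(b,a)&=-\frac{\varphi'(a)\varphi'(b)}{(\varphi(a)-\varphi(b))^2}.\label{g4}
\end{align}
\end{lemma}

\begin{proof}
Compute $QR_aR_cu$ once by the resolvent identity $R_aR_c=(R_a-R_c)/(a-c)$, and once by inserting $P+Q$ between the factors. The result is
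$$
\Big(\ip{R_cu}{k_a}-\frac{\ip{u}{k_a}}{a-c}\Big)l_a+\ip{u}{k_c}\Big(QR_al_c+\frac{l_c}{a-c}\Big)=0 .
$$
The choice $u=k_o$ gives (\ref{g2}), and then (\ref{g1}) follows.

Put $m(a,c)=\ip{R_ck_o}{k_a}$. Computing $\ip{R_bR_ck_o}{k_a}$ in the same two ways, and using (\ref{g1}), we get
$$
\frac{m(a,b)-m(a,c)}{b-c}=\frac{m(a,c)}{a-b}+\gamma(a,b)m(b,c)+\ip{R_bl_c}{k_a},
$$
which simplifies to (\ref{g3}). As $c\to a$ we have $(a-c)\gamma(a,c)\to-1$, so
$$
\gamma(a,b)\gamma(b,a)=-\ip{R_bl_a}{k_a}-(a-b)^{-2}.
$$
By (\ref{lk}) the right side has the same value as in the model. There $\gamma(a,b)=-\varphi'(b)/(\varphi(a)-\varphi(b))$, and (\ref{g4}) follows.
\end{proof}

The next proposition is the main step. If $\Omega$ is a Jordan domain, it is a case of equality in the Cauchy-Schwarz inequality. If $\Omega$ has slits, the contributions of their two sides to (\ref{lk}) partly cancel, and we use (\ref{g4}) to separate them.

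\begin{proposition}\label{p6.2}
For every $a$, the unit vectors $\hat k_a=k_a/\|k_a\|$ and $\hat l_a=l_a/\|l_a\|$ both have spectral measure $\omega_a$.
\end{proposition}

\begin{proof}
The base point is arbitrary, so it suffices to treat $a=o$. Let $u=\hat k_o$ and $v=\hat l_o$, with spectral measures $\sigma_u$ and $\sigma_v$. For $s>0$ let $\sigma=\frac12(s\sigma_u+s\iv\sigma_v)$. We claim that
\be\label{claim}
\frac{d\sigma}{d\omega_o}(x)\ge1\qquad\mbox{for $\omega_o$-almost every }x,
\ee
where the derivative refers to the absolutely continuous part of $\sigma$. Granting this, we have $\sigma\ge\omega_o$ for every $s$. For $s=1$ the total masses agree, so there is equality. The mass that $\sigma$ gives to any Borel set is therefore minimal at $s=1$, and this forces $\sigma_u=\sigma_v=\omega_o$.

Let $\lambda$ be normalized arc length on $\T$, and let $\lambda_x$ be its conditional law given $\chi(t)=x$. By the lemma in the appendix, $\omega_o$-almost every $x$ is of one of two kinds.

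In the first case $\lambda_x$ is a point mass. By (\ref{lk}), (\ref{model}) and (\ref{KL}), the measure $f\mapsto\ip{fv}{u}$ equals $\int f(\chi(t))\,\bar t\,d\lambda(t)$, up to a unimodular constant. Its density with respect to $\omega_o$ thus has modulus $|\int\bar t\,d\lambda_x|=1$. Its variation is at most $\sigma$ by the Cauchy-Schwarz inequality, and (\ref{claim}) follows.

In the second case there are a unimodular $\tau$ and numbers $d_\pm>0$ such that $a=x+r\tau$ and $c=x-r\tau$ lie in $\Omega$ for small $r>0$, and the following hold as $r\to0$:
\begin{itemize}
\item[(i)] $|z-a|^2$ and $|z-c|^2$ are both $(1+o(1))(|z-x|^2+r^2)$, uniformly in $z\in S$;
\item[(ii)] $\varphi(a)$ and $\varphi(c)$ tend to distinct points of $\T$, and
$$
|\varphi'(a)|\to d_+,\quad |\varphi'(c)|\to d_-,\quad 1-|\varphi(a)|\sim rd_+,\quad 1-|\varphi(c)|\sim rd_-;
$$
\item[(iii)] $\omega_o(\{|z-x|<r\})\sim r(d_++d_-)/\pi$.
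\end{itemize}
Put $\theta=(N-c)R_a=I+(a-c)R_a$. By (i), $\|\theta\iv-\theta^*\|\to0$. From (\ref{g2}) and (\ref{g1}),
$$
\ip{\theta l_c}{l_a}=(c-a)\gamma(a,c)\|l_a\|^2,\qquad
\ip{\theta\iv k_c}{k_a}=(c-a)\gamma(a,c)\|k_c\|^2 .
$$
Exchanging $a$ and $c$ replaces $\theta$ by $\theta\iv$. Multiply each identity by its exchanged version to get
$$
\ip{\theta\hat l_c}{\hat l_a}\ip{\theta\iv\hat l_a}{\hat l_c}
=\ip{\theta\iv\hat k_c}{\hat k_a}\ip{\theta\hat k_a}{\hat k_c}
=-(a-c)^2\gamma(a,c)\gamma(c,a).
$$
The right side is $O(r^2)$, by (\ref{g4}) and (ii). In each of the first two products the factors are complex conjugates up to $o(1)$, so all four factors tend to zero. Hence the pairs $\{\hat l_a,(\theta^*)\iv\hat l_c\}$ and $\{\hat k_a,\theta\iv\hat k_c\}$ are asymptotically orthonormal.

Apply Bessel's inequality to $R_au$ with the first pair, and to $R_a^*v$ with the second. Since $\theta\iv R_a=R_c$, we obtain
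\begin{align*}
\|R_au\|^2&\ge(1-o(1))\sum_{b\in\{a,c\}}|\ip{u}{k_b}|^2\|l_b\|^2,\\
\|R_a^*v\|^2&\ge(1-o(1))\sum_{b\in\{a,c\}}|\ip{l_b}{v}|^2\|k_b\|^2 .
\end{align*}
By (\ref{KL}), $|\ip{u}{k_b}\ip{l_b}{v}|=|\varphi'(b)|$ and $\|k_b\|\|l_b\|=|\varphi'(b)|/(1-|\varphi(b)|^2)$. Therefore, by (ii),
$$
r\int\frac{d\sigma(z)}{|z-a|^2}\ge r\|R_au\|\,\|R_a^*v\|\ge(1-o(1))\sum_{b\in\{a,c\}}\frac{r|\varphi'(b)|^2}{1-|\varphi(b)|^2}\to\frac{d_++d_-}{2}.
$$
On the other hand, (i), (iii) and the Besicovitch differentiation theorem show that the left side tends to $\frac{d\sigma}{d\omega_o}(x)\cdot\frac{d_++d_-}2$ for almost every such $x$. This proves (\ref{claim}).
\end{proof}

\section{Limit theorems: sufficiency}
\label{s7}

We keep the assumptions and notation of the previous section. Let $M_\Omega$ be the closed span of the vectors $k_a$ and $l_a$, $a\in\Omega$.

\begin{proposition}\label{p7.1}
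The space $M_\Omega$ reduces $N$ and $P$, and on it the pair $(N,P)$ is unitarily equivalent to the Hardy model of $\Omega$. The spaces belonging to different components are orthogonal.
\end{proposition}

\begin{proof}
By Proposition \ref{p6.2}, the identity
$$
\ip{fk_b}{k_a}\,L(a,b)=\ip{fl_a}{l_b}\,K(a,b)
$$
holds for $a=b$. Both sides are holomorphic in $a$ and antiholomorphic in $b$, so it holds for all $a,b$. Take $f=r_c$ and use (\ref{g1}) and (\ref{g2}). With $\Theta=K/L$, this gives
\be\label{theta}
\gamma(a,c)\,\Theta(c,b)=-\gamma(c,a)\,\Theta(a,b).
\ee
By (\ref{g4}) the function $\gamma$ has no zeros, so $\Theta(a,b)/\Theta(c,b)$ does not depend on $b$. From (\ref{KL}) and $K(a,o)=1$ we conclude that
$$
\Theta(a,b)=\frac{\Theta(a,o)\Theta(o,b)}{\Theta(o,o)}=\frac1{\varphi'(a)\overline{\varphi'(b)}}.
$$
Now (\ref{KL}) determines $K^2$, and (\ref{g4}) with (\ref{theta}) determines $\gamma^2$. The signs are fixed by $K(o,o)=1$ and by the pole of $\gamma$ on the diagonal. So $K$, $L$ and $\gamma$ coincide with those of the model.

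The vectors (\ref{model}) span $L^2(\T)$. Hence there is a unitary map of $M_\Omega$ onto $L^2(\T)$ that sends $k_a$ and $l_a$ to their counterparts. The space $M_\Omega$ reduces $P$, which becomes the projection onto $H^2$. By the definition of $k_a,l_a$ and by (\ref{g1})--(\ref{g3}), the matrix elements of $R_o$ between these vectors are determined by $K$, $L$ and $\gamma$. So the compression of $R_o$ to $M_\Omega$ becomes multiplication by $1/(\chi-o)$.

By Proposition \ref{p6.2}, the norms $\|R_ok_a\|$ and $\|R_ol_a\|$ also have the same values as in the model. Nothing is lost in the compression, and so $M_\Omega$ is invariant under $R_o$. The restriction is normal. Hence $M_\Omega$ reduces $R_o$, and with it $N$.

If $a$ lies in another component, then $1/(\chi-a)\in H^\iy$. So $QR_aP$ vanishes on the reducing subspace $M_\Omega$, and $k_a$, $l_a$ are orthogonal to it.
\end{proof}

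We can now finish the proof of Theorem \ref{thm1}. Let $H'$ be the orthogonal complement of all the $M_\Omega$, and let $P',Q'$ be the restrictions of $P,Q$ to it. For real $f$, the contribution of $M_\Omega$ to $\|QfP\|_2^2$ is
$$
\sum_{k\ge1}k\,|(f\circ\chi)_k|^2=\frac1{4\pi}\int_\Omega|\nabla f^S|^2\,dA,
$$
where the subscript denotes a Fourier coefficient. Since $\nabla f^S=\nabla f$ almost everywhere on $S$, assumption (b) and (\ref{cov}) leave
$$
\|Q'fP'\|_2^2+\int|\dbar f|^2d\rho=\frac1{4\pi}\int_S|\nabla f|^2\,dA .
$$
Polarize this identity and apply it to $f^2$ and $g^2$, where $f,g$ are real test functions with disjoint supports. Both integrals vanish, and what remains is
$$
0=\mathrm{Re}\ \trace(P'g^2Q'f^2P')=-\|gP'f\|_2^2 .
$$
So $P'$ commutes with the spectral projections of $N$. Thus $H'$ is inert, and contributes nothing before or after tilting.

On $M_\Omega$, a tilt by $g$ replaces $H^2$ by $e^{(g\circ\chi)/2}H^2$. Dividing by the outer function of the same modulus, we see that this space is $\eta H^2$ for a unimodular function $\eta$. Multiplication by $\eta$ is unitary and commutes with $N$. Consequently $\|Q^gfP^g\|_2=\|QfP\|_2$ for all real $f$ and $g$, and (\ref{laplace}) becomes
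$$
\lim\log\E_ne^{Y_f}=\tfrac12C(f,f)=\tfrac12\cE_S(f).
$$
This holds along every free ultrafilter, hence as an ordinary limit, and (a) follows.

It remains to realize a given continuum $S$. For a point, take measures on circles shrinking to it. Otherwise choose analytic Jordan curves $S_j$ that converge to $S$ in the Hausdorff metric, for instance level curves of the Green functions of polygonal trees that approximate $S$. By Beurling's estimate the functions $f^{S_j}$ are equicontinuous. Every limit of them is bounded, harmonic off $S$ and equal to $f$ on $S$. So $f^{S_j}\to f^S$, and $\cE_{S_j}(f)\to\cE_S(f)$ by (\ref{energy}).

For arc length on $S_j$, the variable $Y_{f,n}$ converges in law to a Gaussian of variance $\cE_{S_j}(f)$. This is the strong Szeg\H{o} theorem of \cite{Jo22}, with the variance in the form given in \cite{JW}. Let $\m_n$ be arc length on $S_{j(n)}$, where $j(n)\to\iy$ slowly enough that (b) holds for a countable family of test functions which is dense in $C^1$. By (\ref{lip}) it then holds for all test functions. Theorem \ref{thm1} is proved.

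\section*{Appendix: On two-sided boundary points}

Here we justify the alternative used in Proposition \ref{p6.2}. The argument is that of Bishop, Carleson, Garnett and Jones \cite{BCGJ} for the two sides of a Jordan curve. It rests on two known facts, for which see \cite[Ch.~VI]{GM} and \cite[Ch.~6]{Po}.

The first is Beurling's inequality. For two disjoint simply connected domains with fixed poles, the product of the harmonic measures of a disk of radius $r$ about a common boundary point is $O(r^2)$. The second is due to Makarov and Pommerenke. Let $T_0$ be the set of $t\in\T$ at which the conformal map $\chi$ has a finite nonzero angular derivative. Then, after removal of a $\lambda$-null set, $\chi$ maps $\T\setminus T_0$ into a set of zero length.

\medskip\noindent
{\bf Lemma.} {\it For $\omega_o$-almost every $x$, either $\lambda_x$ is a point mass, or properties (i)--(iii) in the proof of Proposition \ref{p6.2} hold for suitable $\tau$ and $d_\pm$.}

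\begin{proof}
Let $S'$ be the set of $x$ for which $\lambda_x$ is not a point mass. It is covered by countably many sets of the form $\{x:\lambda_x(I_1)\lambda_x(I_2)>0\}$, where $I_1,I_2$ are disjoint closed arcs. Fix such a pair. Let $\mu_j$ be the image of $\lambda|_{I_j}$ under $\chi$, so that $d\mu_j/d\omega_o=\lambda_x(I_j)$.

Take disjoint thin collars $U_1,U_2\subset\D$ along slightly larger arcs. Then $\mu_j$ is at most a constant times the harmonic measure of $\chi(U_j)$. By Beurling's inequality and the Besicovitch differentiation theorem, $\omega_o(\{|z-x|<r\})=O(r)$ for almost every $x\in S'$. So the restriction of $\omega_o$ to $S'$ vanishes on sets of zero length. By the second fact, $\lambda_x$ is carried by $T_0$ for almost every $x\in S'$.

If $t\in T_0$ and $\chi(t)=x$, then the images of Stolz angles at $t$ contain truncated sectors at $x$, with axis $-t\chi'(t)$ and opening arbitrarily close to $\pi$. Small sectors that come from different points $t$ are disjoint. So for almost every $x\in S'$ there are exactly two such points $t_\pm$, and their axes have opposite directions $\pm\tau$.

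The set $S$ avoids the sectors. Hence $\mathrm{Re}((z-x)\bar\tau)=o(|z-x|)$ as $z\to x$ in $S$, which gives (i). The definition of the angular derivative gives (ii), with $d_\pm=1/|\chi'(t_\pm)|$.

Finally, $T_0$ is a countable union of sets on which $\chi$ is Lipschitz. By the area formula, the image of $\lambda|_{T_0}$ is carried by a countably rectifiable set, and its density with respect to length is $(d_++d_-)/2\pi$ almost everywhere on $S'$. The rest of $\omega_o$ is singular to it. The density theorem for rectifiable measures now gives (iii).
\end{proof}

\end{document}
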